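\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\Bun}{{\rm Bun}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\IC}{{\rm IC}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\SSupp}{SS}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}

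\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Vanishing cycles on the projective line and Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove that Nakajima's original definition of the Coulomb branch agrees with the one now in use. Consider a connected reductive group $G$ and a symplectic representation $\bM$ with vanishing anomaly, not necessarily of cotangent type. Nakajima proposed that the functions on the Coulomb branch are given by the vanishing cycle cohomology of the moduli space of gauged maps from the sphere. We identify this cohomology with the algebra built on the affine Grassmannian by Braverman, Dhillon, Finkelberg, Raskin and Travkin, and likewise for its quantization. We obtain this from two results on sheaves. On any curve, the direct image of the Donaldson-Thomas sheaf of gauged maps is the pullback of Lysenko's theta sheaf. On the projective line, this direct image and the ring object of the Coulomb branch have the same pairing with every object of the Satake category.
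\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection*{Gauged maps and their vanishing cycles}

All varieties, stacks and coefficients are complex. Let $G$ be a connected reductive group, and $(\bM,\omega)$ a symplectic representation of $G$ with moment map $\mu$. Let $C$ be a smooth projective curve with a theta characteristic $K_C^{1/2}$. To a $G$-bundle $\mT$ we attach the vector bundle $\mV=\bM_\mT\otimes K_C^{1/2}$. The stack of gauged maps is:
\begin{align*}
\pi:\mM=\{(\mT,\Phi)\;|\;\Phi\in H^0(C,\mV),\ \mu(\Phi)=0\}\to\Bun_G
\end{align*}
It is the critical locus of the functional $\frac12\int_C\omega(\Phi,\bar\partial_A\Phi)$, taken modulo gauge transformations. The finite-dimensional reductions of this functional make $\mM$ a d-critical stack. A square root of the line bundle $\mD=\det R\Gamma(C,\mV)$ orients it, and the vanishing cycles of the reductions then glue to a Donaldson-Thomas perverse sheaf \cite{BBDJS}, \cite{BBBJ}. We denote by $P$ its shift by $[-\dim\Bun_G]$, and we call $\Theta=\pi_!P$ the period sheaf.

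\subsection*{Coulomb branches}

In \cite{Nak}, Nakajima proposed that, for $C=\bP^1$, the compactly supported cohomology of these vanishing cycles gives the coordinate ring of the Coulomb branch of the three-dimensional gauge theory $(G,\bM)$. His evidence was a comparison of graded dimensions with the monopole formula of \cite{CHZ}.\medskip

In order to define a product, Braverman, Finkelberg and Nakajima \cite{BFN} changed the moduli problem. They assumed that $\bM$ is of cotangent type, and replaced the sphere by a formal disc with doubled origin. Braverman, Dhillon, Finkelberg, Raskin and Travkin \cite{BDFRT} extended this second definition to all symplectic representations with vanishing anomaly. This condition provides an equivariant square root of the determinant bundle on the affine Grassmannian $\Gr$ of $G$. Using the categorical Weil representation, they construct a ring object $\mA$ on $\Gr$ and put:
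\begin{align*}
\mathbf{A}(G,\bM)=H^\ast_G(\Gr,\mA)
\end{align*}
The problem solved here is whether the original definition gives the same answer.

\subsection*{The main result: Nakajima's proposal}

Let $\mB$ be the stack of $G$-bundles on $\bP^1$ framed at $\infty$. It is smooth of dimension $0$, its stabilizers are unipotent, and $\Bun_G=[\mB/G]$. For a quasi-compact $G$-stable open substack $U\subset\mB$, we view $R\Gamma_c(U,\Theta)=R\Gamma_c(U\times_{\Bun_G}\mM,P)$ as a complex on $BG$. The equivariant vanishing cycle cohomology of $\mM$ with compact supports is:
\begin{align}\label{defH}
\mH(G,\bM)=\varinjlim_U H^\ast(BG,R\Gamma_c(U,\Theta))
\end{align}
Supports are thus compact on the framed moduli space, and $G$-equivariance is taken in the sense of Borel. Corollary \ref{cormonopole} also computes the group obtained by taking compact supports along $BG$.

\begin{theorem}(Theorem \ref{theoNak})
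For every symplectic representation $\bM$ with vanishing anomaly, there is a natural isomorphism of $\bZ\times\pi_1(G)$-graded $H^\ast(BG)$-modules:
\begin{align*}
\mathbf{A}(G,\bM)\simeq\mH(G,\bM)
\end{align*}
It matches the filtration by Schubert varieties with the Harder-Narasimhan filtration. Its version equivariant for the rotation of $\bP^1$ computes the quantized Coulomb branch.
\end{theorem}

In particular, $\mH(G,\bM)$ carries the expected ring structure. This product is transported from $\Gr$: we do not construct it by correspondences on $\bP^1$.

\subsection*{The main result: sheaf-theoretic version}

The theorem follows from two statements about the period sheaf. The first one holds in every genus.

\begin{theorem}(Theorem \ref{theotheta})
For any curve $C$ and any square root of $\mD$, the period sheaf $\Theta$ is, up to a shift, the pullback of Lysenko's theta sheaf from the stack of metaplectic bundles. Its stalk at $\mT$ is one-dimensional, and lies in degree $h^0(C,\mV)$.
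\end{theorem}

For the second one, let $u:\Gr\to\Bun_G(\bP^1)$ be the map which modifies the trivial bundle at $0$.

\begin{theorem}(Theorem \ref{theolocglob})
For every $G[[z]]$-equivariant constructible complex $\mF$ with compact support on $\Gr$, there is a natural isomorphism of complexes on $BG$:
\begin{align*}
R\Gamma(\Gr,\mF\otimes^!\mA)\simeq R\Gamma(\Gr,\mF\otimes u^\ast\Theta)
\end{align*}
\end{theorem}

The two complexes on $\Gr$ are not isomorphic in general. The first is constructible along the $G[[z]]$-orbits, whereas $u^\ast\Theta$ jumps along the opposite orbits.

\subsection*{Applications: monopole formula and Hecke operators}

We deduce that $\mH(G,\bM)$ is free over $H^\ast(BG)$ and satisfies the monopole formula, without any polarization of $\bM$ (Corollary \ref{cormonopole}). We also recover the isotypic components of the Plancherel algebra of \cite{BZSV} from the Hecke translates of the period sheaf on $\bP^1$ (Corollary \ref{corHecke}).

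\subsection*{Sketch of the proof of the main theorem}

Over a Schubert variety $X\subset\Gr$, the lattices $g\bM[[z]]$ form a family of Lagrangians $L$ in a finite-dimensional symplectic space $E\oplus E^\ast$. Here $E$ is spanned by negative powers of $z$, and $E^\ast$ by nonnegative ones. The sphere sees the position of $L$ relative to $E$, and the doubled disc sees its position relative to $E^\ast$.\medskip

Both are controlled by a single complex $\mG$ on $X\times E\times\bA^1$, a topological model of the Gaussian distribution on $E$ annihilated by $L$. The proof has three steps:
\begin{itemize}
\item The Donaldson-Thomas sheaf is the sheaf of vanishing cycles of the corresponding complex over $\Bun_G$. It follows that the integral of $\mG$ over $E$ is $u^\ast\Theta$.
\item The costalk of $\mG$ at $0\in E$ is the ring object $\mA$.
\item The rotation of $\bP^1$ preserves $\mG$ and contracts $E$. It also moves the points of $X$, so the costalk and the integral differ. They become equal after taking the cohomology of the projective variety $X$.
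\end{itemize}

\subsection*{Content}

Section \ref{secttool} fixes the sheaf-theoretic formalism and the contraction statements. Section \ref{sectgauss} constructs the complex $\mG$ over the Lagrangian Grassmannian. Section \ref{sectDT} defines the Donaldson-Thomas sheaf of gauged maps and computes the period sheaf. Section \ref{sectP1} treats the projective line, and Section \ref{sectapp} contains the applications.

\subsection*{Relations to other works}

The theta sheaf was introduced by Lysenko \cite{Lys}, and its local theory is due to Lafforgue and Lysenko \cite{LL}. The closest earlier result is the theorem of \cite{BDFRT} that, for $G=\Sp(\bM)$, the ring object is a Radon transform of the theta sheaf on $\bP^1$. The case of a general group does not follow from it by base change, because $\mA$ is a $!$-pullback from $\Sp(\bM)$ while $\Theta$ is a $\ast$-pullback. Another construction of Coulomb branches of non-cotangent type was given by Teleman \cite{Tel}.\medskip

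The shifted symplectic geometry of gauged maps is studied in \cite{GR}. Khan, Kinjo, Park and Safronov \cite{KKPS} use vanishing cycles to define the period sheaves predicted in \cite{BZSV}, and compute them for cotangent bundles by dimensional reduction. Botta and Tamagni \cite{BT} construct an action of Coulomb branch algebras on the critical cohomology of based quasimaps.\medskip

Our tools have the following sources. The description of $R\Gamma(C,\mV)$ by two Lagrangians goes back to Mumford \cite{Mum}, and generating forms are the linear case of H\"ormander's phase functions \cite{Hor}. Exponentials are encoded by an additional variable as in Tamarkin \cite{Tam}. The contraction principle is the simplest case of hyperbolic localization \cite{Bra}. Its use in Lemma \ref{lemdimred} follows Davison \cite{Dav} and Davison and P\u{a}durariu \cite{DP}.

\section{Exponential sheaves and contractions}\label{secttool}

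In this section, and in the rest of the paper, complexes are algebraically constructible in the analytic topology, and functors are derived. For a closed semialgebraic subset $Z$ we also use the real constructible complex $K_Z=K\otimes\bC_Z$. We write $\omega_Y$ for the dualizing complex of $Y$, and $\otimes^!$ for the $!$-restriction of $\boxtimes$ to the diagonal. Recall that the shifted pullback along a smooth surjection with connected fibres is fully faithful on perverse sheaves and preserves simple objects \cite[4.2.5, 4.2.6]{BBD}.

\subsection{Negligible complexes}

For a function $f$, with zero locus $i_0:f^{-1}(0)\to Y$, we put:
\begin{align*}
\phi_f(K)=i_0^!(K_{\re f\geq0})
\end{align*}
This is dual to the formula of \cite[Exercise VIII.13]{KS}, so $\phi_f$ is the perverse exact functor of vanishing cycles.\medskip

Consider the projection $p_Y:Y\times\bA^1\to Y$. Let $t$ be the coordinate of $\bA^1$ and $\tau$ the dual coordinate. A complex on $Y\times\bA^1$ is called \emph{negligible} if it is pulled back from $Y$. Equivalently, its singular support lies in $\{\tau=0\}$ \cite[Propositions 2.7.8, 5.4.5]{KS}. Negligible complexes form a thick subcategory. It is stable under perverse truncations and subquotients, under direct and inverse images in the variable $Y$, and under tensor product with complexes on $Y$.\medskip

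We write $\approx$ for an isomorphism in the quotient category. This category inherits the perverse $t$-structure, whose heart is the Serre quotient. Suppose that the perverse cohomology sheaves of $K$ have altogether one non-negligible composition factor $S$, lying in degree $j$. Then $K\approx S[-j]$, and this isomorphism is unique up to a scalar.\medskip

Integration against the exponential of $t$ is modelled by:
\begin{align*}
\Exp(K)=(p_Y)_!(K_{\re t\geq0})
\end{align*}
This functor commutes with $\ast$-pullbacks, with $!$-pushforwards and with tensor product by complexes on $Y$. Adjunction gives a morphism $\phi_t\to\Exp$, and both functors kill negligible complexes. On complexes which are equivariant for a scaling of $t$, the functor $\Exp$ is a fibre of the Fourier-Sato transform. There it also commutes with $!$-pullbacks \cite[Proposition 3.7.13]{KS}.

\subsection{Two contraction lemmas}

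Let $E$ be a vector space. We denote by $\pi$ any projection forgetting a factor $E$, and by $i$ its zero section. Suppose that $\bR_{>0}$ acts linearly on $E$ with positive weights. The contraction principle \cite[Proposition 3.7.5]{KS} says that the natural morphism
\begin{align}\label{contraction}
i^!K\to\pi_!K
\end{align}
is an isomorphism for every real constructible $K$ on $Y\times E$ which is locally constant on the orbits.

\begin{lemma}\label{lemdimred}
Let $K$ be a complex on $B\times E\times\bA^1$ which is equivariant for $(v,t)\mapsto(av,a^2t)$. Then $\pi_!\phi_tK\to\pi_!\Exp K$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $o$ be the zero section of $B\times E\times\bA^1\to B$. Applying \eqref{contraction} to $\phi_tK$ on $B\times E$ identifies the source with $o^!(K_{\re t\geq0})$. Applying it to $K_{\re t\geq0}$, for the vector space $E\times\bA^1$, identifies the target with the same complex. All three morphisms are counits of adjunction, so they are compatible.
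\end{proof}

\begin{lemma}\label{lemproj}
Let $\bC^\ast$ act on a projective variety $X$, linearly on $E$ with nonzero weights of the same sign, and trivially on $\bA^1$. Let $K$ be a complex on $X\times E\times\bA^1$ which is locally constant on the orbits. Then the following morphism is an isomorphism:
\begin{align*}
R\Gamma(X,\Exp i^!K)\to R\Gamma(X,\Exp\pi_!K)
\end{align*}
\end{lemma}

\begin{proof}
We may assume that the weights are positive. As $\bR_{>0}$ is contractible, $K$ is $\bR_{>0}$-equivariant \cite[Proposition 3.7.2]{KS}. So is its direct image $K'$ on $E\times\bA^1$. Since $X$ is proper, base change identifies our morphism with $\Exp$ applied to $i^!K'\to\pi_!K'$. This is an isomorphism by \eqref{contraction}.
\end{proof}

\section{Gaussian sheaves}\label{sectgauss}

In this section, $E$ is a vector space of dimension $e$, and $\Lambda$ is the Lagrangian Grassmannian of $E\oplus E^\ast$, of dimension $d$. We denote by $\tL\to\Lambda$ the $\mu_2$-gerbe of square roots of $\det L\otimes\det E$, where $L$ is the tautological bundle. All constructions are equivariant under $\GL(E)$.

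\subsection{Generating forms}

\begin{definition}
A \emph{generating form} over $B$ consists of a vector bundle $N$, a surjection $\rho:N\to E\otimes\mathcal{O}_B$ whose kernel $F$ has even rank, and a symmetric bilinear form $\beta$ on $N$ such that $N\to F^\ast$ is surjective. We write $Q(n)=\beta(n,n)/2$.
\end{definition}

For $n\in F^\perp$, the linear form $\beta(n,-)$ descends to an element $\xi(n)\in E^\ast$. The map $(\rho,\xi)$ is injective on $F^\perp$, because $F\cap\ker\beta=0$. Its image $L$ is Lagrangian, because $\beta$ is symmetric and $F^\perp$ has rank $e$. We say that $Q$ generates $L$. The complexes $[N\to N^\ast]$ and $[L\to E^\ast]$ are then quasi-isomorphic, so $\ker\beta=L\cap E$.\medskip

From $\det N=\det L\otimes\det F^\ast$ and $\det N=\det E\otimes\det F$ we get:
\begin{align*}
(\det N)^{\otimes2}\simeq\det L\otimes\det E
\end{align*}
Suppose that the map $B\to\Lambda$ is lifted to $s:B\to\tL$. We denote by $\varepsilon$ the sign local system of the $\mu_2$-torsor of isomorphisms between $\det N$ and the square root given by $s$.\medskip

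For $r$ even, let $\Omega_r$ be the variety of generating forms on $N=E\oplus\bC^r$, where $\rho$ is the projection. It is open in $\Sym^2N^\ast$. The connected group $H_r=\{g\in\GL(N)\;|\;\rho g=\rho\}$ acts on it.

\begin{lemma}\label{lemuniv}
The map $\Omega_r\to\Lambda$ is smooth, and each nonempty fibre is one $H_r$-orbit. It is surjective if $r\geq e$.
\end{lemma}

\begin{proof}
The tangent space of $\Lambda$ at $L$ is $\Sym^2L^\ast$. The differential of the map is the restriction of forms to $F^\perp\simeq L$, which is surjective.\medskip

A Lagrangian $L$ is determined by its projection $E_0\subset E$ and by a symmetric form $A_0$ on $E_0$. Let $\beta$ generate $L$. Split off orthogonally a maximal nondegenerate subspace of $F$. What remains of $F$ is isotropic, and $\beta$ identifies it with $(E/E_0)^\ast$. A section of $\rho$ gives a form $A$ on $E$ extending $A_0$, and changing the section changes $A$ into any other extension. So, for one fixed extension $A$, the form $Q$ is conjugate to:
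\begin{align*}
\tfrac12A(v,v)+\langle w,v\rangle+y_1^2+\cdots+y_m^2,\qquad v\in E,\quad w\in(E/E_0)^\ast
\end{align*}
Conversely, this form generates $L$, and it exists as soon as $r\geq\dim E/E_0$.
\end{proof}

\subsection{Absence of contributions from infinity}

For a generating form over $B$, we put:
\begin{align*}
\kappa=(\rho,Q):N\to B\times E\times\bA^1,\qquad K_Q=\kappa_!\bC_N[\rk N]
\end{align*}
The map $\kappa$ is not proper, but it behaves like a proper map modulo negligible complexes.

\begin{lemma}\label{leminfty}
Let $\mF$ be a complex on $B$, and $\mF_N$ its pullback to $N$.
\begin{enumerate}
\item[$i)$] The cone of $\kappa_!\mF_N\to\kappa_\ast\mF_N$ is negligible.
\item[$ii)$] The morphism $\kappa_!\phi_Q\mF_N\to\phi_t\kappa_!\mF_N$ is an isomorphism.
\item[$iii)$] If $B$ is smooth, every covector of $\SSupp(K_Q)$ with $\tau\neq0$ has the form $\tau(dt-dQ)_n$ with $n\in F^\perp$.
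\end{enumerate}
\end{lemma}

\begin{proof}
The statements are local on $B$. We may embed $B$ in a smooth variety to which the form extends. So we assume that $B$ is smooth and $N=B\times E\times F$. Put $Y=B\times E\times\bA^1$. Let $K$ be the direct image of $\mF_N$ under the embedding of $N$ in $Y\times F$ as the graph of $Q$. Its singular support consists of the covectors $\zeta+\tau(dt-dQ)$ with $\zeta\in\SSupp(\mF)$. Let $\bar F=\bP(F\oplus\bC)$, and let $j:Y\times F\to Y\times\bar F$ be the inclusion.\medskip

We claim that, over the boundary, $\SSupp(j_!K)\cup\SSupp(j_\ast K)$ contains no covector with $\tau\neq0$ whose component along $\bar F$ is zero. Suppose that it contains one. Choose linear coordinates $w_k$ on $F$ such that $u_1=1/w_1$ and $u_k=w_k/w_1$, for $k\geq2$, are coordinates near its base point. By \cite[Proposition 6.3.2]{KS}, there is a sequence in $\SSupp(K)$ with the following properties. Its base points, and all its components except the one on $du_1$, converge to those of our covector. The product of $u_1$ with the component on $du_1$ tends to zero.\medskip

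As $\tau\neq0$, the derivative $\partial_vQ$ is bounded along this sequence, and:
\begin{align*}
w_1\partial_{w_k}Q\to0\quad(k\geq2),\qquad\sum_kw_k\partial_{w_k}Q\to0
\end{align*}
It follows that $\partial_wQ\to0$. Hence $\beta((v,w),-)$ is bounded. Since $v$ is bounded and $\beta:F\to N^\ast$ is injective, $w$ is bounded. This is absurd, and the claim is proved.\medskip

Now use the estimate \cite[Proposition 5.4.4]{KS} for the proper projection $Y\times\bar F\to Y$. Applied to the cone of $j_!K\to j_\ast K$, it gives $i)$. Applied to $j_!K$, it gives $iii)$. The claim also shows that $\phi_tj_!K$ vanishes on the boundary. This gives $ii)$, because $\phi_t$ commutes with proper direct images.
\end{proof}

We will also use the effect of adding a hyperbolic plane. Restriction to $x=0$, followed by integration in $y$, gives:
\begin{align}\label{hypplane}
K_{Q\oplus xy}\approx K_Q
\end{align}
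Indeed, on the open set $x\neq0$ one can use $t$ as a coordinate in place of $y$, so this set has a negligible contribution.

\subsection{The Gaussian sheaf}

The Lagrangians transverse to $E^\ast$ are the graphs of the forms $A\in\Sym^2E^\ast$. Over this open set $L\simeq E$, so the gerbe $\tL$ is trivial.

\begin{definition}
Consider the hypersurface $t=A(v,v)/2$ in $\Sym^2E^\ast\times B\mu_2\times E\times\bA^1$, with the local system given by the sign character of $\mu_2$. The \emph{Gaussian sheaf} $\mG$ is the intersection complex of its closure in $\tL\times E\times\bA^1$, shifted by $[-d]$.
\end{definition}

It is equivariant under $\GL(E)$ and under $(v,t)\mapsto(av,a^2t)$.

\begin{proposition}\label{propgauss}
For a generating form over $B$ and a lift $s:B\to\tL$, there is an isomorphism compatible with base change:
\begin{align*}
\theta_Q:s^\ast\mG\approx K_Q\otimes\varepsilon
\end{align*}
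For each value of $r=\rk F$, such a system of isomorphisms is unique up to one scalar.
\end{proposition}

\begin{proof}
It suffices to treat the universal base $[\Omega_r/H_r]\times_\Lambda\tL$. We show that $K_Q\otimes\varepsilon$ has exactly one non-negligible composition factor, and that this factor, in its degree, is $s^\ast\mG$. The groups $H_r$ and $\GL(E)$ are connected, so we can check this over $\Omega_r$.\medskip

By Lemma \ref{leminfty} $iii)$, the part of $\SSupp(K_Q)$ where $\tau\neq0$ lies in the image of $F^\perp\times\bC^\ast$. This variety is irreducible, and has the dimension of $\Omega_r\times E\times\bA^1$. The singular support of a non-negligible composition factor is Lagrangian, so it contains the whole image. Such a factor therefore stays non-negligible over the dense open subset of $\Omega_r$ where $L$ is a graph.\medskip

Over this subset, $N$ is the orthogonal sum of $F^\perp\simeq E$ and $F$. So $Q=A(v,v)/2+q(w)$, with $q$ nondegenerate of even rank. Locally $q$ is a sum of hyperbolic planes. By \eqref{hypplane}, there is then exactly one non-negligible factor, a local system of rank one on $t=A(v,v)/2$ placed in degree $-e$. The orthogonal group of $q$ acts on the vanishing cycle of $q$ by the determinant. Hence this local system is that of the square roots of the discriminant of $q$. Its product with $\varepsilon$ is the sign character of $\mu_2$. A simple perverse sheaf is determined by any nonzero restriction to an open subset, and smooth pullback preserves intersection complexes. The result follows.
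\end{proof}

Let $E'=E\oplus E_1$, with $\dim E_1$ even. Let $p:E'\to E$ and $\iota:E\to E'$ be the projection and the inclusion, and let $\mG'$ be the Gaussian sheaf of $E'$. On the open set of Lagrangians $L'$ with $L'\cap E_1=0$, let ${\rm red}(L')$ be the image of $L'\cap E_1^\perp$ in $E_1^\perp/E_1=E\oplus E^\ast$. The map ${\rm red}$ is a bundle of affine spaces. It lifts to the gerbes, and it has the section $\sigma(L)=L\oplus E_1^\ast$.

\begin{lemma}\label{lemred}
There is an isomorphism $p_!\mG'\approx{\rm red}^\ast\mG$, compatible with the $\theta_Q$ up to scalars. It induces an isomorphism $\sigma^\ast\mG'\approx\iota_\ast\mG$.
\end{lemma}

\begin{proof}
If $(N,\rho',\beta)$ generates $L'$, then $(N,p\rho',\beta)$ generates ${\rm red}(L')$. The two complexes $K_Q$ are related by $p_!$. Proposition \ref{propgauss} thus gives the first isomorphism after pullback to the variety of generating forms of $E'$, for any large $r$. So each side has a single non-negligible composition factor. The isomorphism between these factors descends by Lemma \ref{lemuniv}, and it is unique up to a scalar.\medskip

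If $Q$ generates $L$, then $Q+\langle w,v_1\rangle$, with $v_1\in E_1$ and $w\in E_1^\ast$, generates $\sigma(L)$. Translation in $w$ shows that $\sigma^\ast\mG'$ is negligible where $v_1\neq0$. Hence $\sigma^\ast\mG'\approx\iota_\ast p_!\sigma^\ast\mG'\approx\iota_\ast\mG$.
\end{proof}

\begin{lemma}\label{lemULA}
Let $s:X\to\tL$ be a map from any variety, let $\gamma:X\to X\times\tL$ be its graph, and let $\mF$ be a complex on $X$. The following natural morphism has a negligible cone:
\begin{align*}
\mF\otimes s^\ast\mG=\gamma^\ast(\mF\boxtimes\mG)\to\gamma^!(\mF\boxtimes\mG)[2d]
\end{align*}
\end{lemma}

\begin{proof}
Generating forms exist \'etale locally on $\Lambda$, so we can replace $\mG$ by $\kappa_!\bC_N$. By Lemma \ref{leminfty} $i)$, we can also replace $\kappa_!$ by $\kappa_\ast$ in the target. Base change identifies the source with $\kappa_!\mF_N$. It identifies the new target with $\kappa_\ast\mF_N$, since $N$ is smooth over its base. The resulting morphism is the one which forgets supports, and we apply Lemma \ref{leminfty} $i)$ again.
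\end{proof}

\subsection{The two local theta sheaves}\label{secttwotheta}

We define two complexes on $\tL$:
\begin{align*}
\mS_E=\Exp\pi_!\mG,\qquad\mS_{E^\ast}=\Exp i^!\mG
\end{align*}
By Proposition \ref{propgauss}, the stalk of $\mS_E$ at $L$ is $R\Gamma_c(\{\re Q\geq0\})[\rk N]$. If $\ker\beta$ has dimension $k$, this set is the product of $\bC^k$ with the cone $|x|\geq|y|$ in $\bR^{\rk N-k}\times\bR^{\rk N-k}$. So the stalk is one-dimensional, and lies in degree $k=\dim L\cap E$.\medskip

The pullback of $\mS_E$ to $\Omega_r$ is, up to a shift and the twist by $\varepsilon$, the Fourier transform of the direct image of $\bC_N$ under the finite map $N\to\Sym^2N$, $n\mapsto n^2$. By \cite{Lys}, this transform is the sum of two intersection complexes, attached to local systems of rank one on the forms of corank $0$ and of corank $1$. The corresponding strata of $\Lambda$ are an affine space and a bundle of affine spaces over $\bP(E)$. They are simply connected, so a local system of rank one on the gerbe over either of them is determined by the action of $\mu_2$. Thus $\mS_E[d]$ is the theta sheaf attached in \cite{LL} to the Lagrangian $E$.\medskip

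In the same way, Lemma \ref{leminfty} $i)$ and base change compute the pullback of $\mS_{E^\ast}$ to $\Omega_r$. Up to a shift and the twist by $\varepsilon$, it is the pullback along the smooth map $\beta\mapsto\beta|_F$ of the analogous Fourier transform for $F$. In particular, $\mS_{E^\ast}$ is perverse up to a shift.

\section{DT theory of gauged maps}\label{sectDT}

In this section, $C$ is any smooth projective curve with a theta characteristic, and we fix a square root $\mD^{1/2}$ on $\Bun_G$.

\subsection{Critical charts and the DT sheaf}

The functional $\frac12\int_C\omega(\Phi,\bar\partial_A\Phi)$ is quadratic in $\Phi$. Its Hessian is the Dolbeault complex of $\mV$, with the pairing of Serre duality. Removing nondegenerate directions leaves an object of the following kind.

\begin{definition}
Let $B\to\Bun_G$ be smooth. A \emph{quadratic model} over $B$ is a vector bundle $N$ with a symmetric form $\beta$, together with a quasi-isomorphism $[N\xrightarrow{\beta}N^\ast]\simeq R\Gamma(C,\mV)$ which takes the tautological self-duality to Serre duality.
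\end{definition}

Consider the function $Q(n)=\beta(n,n)/2$ on the total space of $N$. Its derivative along the fibres vanishes exactly when $n$ is a section $\Phi\in H^0(C,\mV)$. A deformation $\eta\in H^1(C,\mathfrak{g}_\mT)$ of the bundle then changes $Q$ by $\frac12\langle\Phi,\eta\Phi\rangle=\langle\eta,\mu(\Phi)\rangle$. The critical locus of $Q$ is therefore $B\times_{\Bun_G}\mM$.

\begin{lemma}\label{lemmodels}
Two quadratic models become isomorphic \'etale locally, after removing nondegenerate summands. The isomorphism respects the identifications with $R\Gamma(C,\mV)$.
\end{lemma}

\begin{proof}
After removing nondegenerate summands, $\beta$ and $\beta'$ vanish at the chosen point. The quasi-isomorphism between the models is then given by isomorphisms $f:N\to N'$ and $g:N^\ast\to(N')^\ast$ with $g\beta=\beta'f$. Compatibility with duality gives a homotopy $h:N^\ast\to N$ such that $f^tg=1+\beta h$. Hence:
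\begin{align*}
f^t\beta'f=\beta+\beta h\beta
\end{align*}
The left hand side is symmetric, so we may replace $h$ by its symmetric part in this identity. The square root $a=(1+h\beta)^{1/2}$ exists \'etale locally, and satisfies $a^t\beta a=\beta+\beta h\beta$. So $fa^{-1}$ is an isometry. Since $a$ has the form $1+h'\beta$, it induces the given identifications of the kernel and of the cokernel, after any base change.
\end{proof}

Quadratic models are thus the critical charts of a d-critical structure on $\mM$. The argument also applies to analytic models, so this is the structure defined by the functional. In a chart, its canonical bundle is $(K_{\Bun_G}\otimes\det N^\ast)^{\otimes2}$, and $(\det N)^{\otimes2}=\mD$. Adding a nondegenerate summand changes both descriptions by its discriminant. Hence $K_{\Bun_G}\otimes\mD^{-1/2}$ is an orientation.\medskip

The Donaldson-Thomas sheaf is constructed in \cite[Theorem 6.9]{BBDJS} and \cite[Theorem 4.8]{BBBJ}. We use it in the form given in \cite[Section 5]{Des}, which allows the charts to be stacks. With our shift, each quadratic model provides an isomorphism:
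\begin{align}\label{DTchart}
P|_{B\times_{\Bun_G}\mM}\simeq\phi_Q(\bC_N[\rk N])\otimes\varepsilon
\end{align}
Here $\varepsilon$ compares the square roots $\det N$ and $\mD^{1/2}$. These isomorphisms commute with smooth base change. When a nondegenerate summand is added, they differ by the Thom-Sebastiani isomorphism.

\subsection{The DT sheaf and the Gaussian sheaf}

Fix a point $x\in C$, a formal coordinate at $x$, and an integer $n\geq1$. Let $B_n$ be the smooth stack of $G$-bundles trivialized to order $2n$ at $x$ and such that $H^0(C,\mV(-nx))=0$. By Serre duality, $H^1(C,\mV(nx))=0$.\medskip

The residue pairing makes $\mV(nx)/\mV(-nx)$ a fixed symplectic space $E_n\oplus E_n^\ast$. Here $E_n=\mV/\mV(-nx)$, and $E_n^\ast$ consists of the polar parts. The subspace $L=H^0(C,\mV(nx))$ is Lagrangian, by the residue theorem and Riemann-Roch. The complex $[L\to E_n^\ast]$ computes $R\Gamma(C,\mV)$, and the residue pairing induces Serre duality. So $\mD^{1/2}$ defines a $G$-equivariant map $s:B_n\to\tL$, and every generating form of $L$ is a quadratic model. Its critical locus embeds in $B_n\times E_n$ through $\rho$.

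\begin{proposition}\label{propDT}
On $B_n\times E_n$ there is a $G$-equivariant isomorphism, well defined up to a scalar:
\begin{align*}
\alpha_n:P\simeq\phi_t(s^\ast\mG)
\end{align*}
When $n$ varies, these isomorphisms are compatible with Lemma \ref{lemred} up to scalars.
\end{proposition}

\begin{proof}
Choose an even $r\geq\dim E_n$, and consider the tautological generating form over $B_n\times_\Lambda\Omega_r$. By \eqref{DTchart}, Lemma \ref{leminfty} $ii)$ and Proposition \ref{propgauss}, we have over this base:
\begin{align}\label{alphaloc}
P\simeq\kappa_!\phi_Q(\bC_N[\rk N])\otimes\varepsilon\simeq\phi_t(K_Q\otimes\varepsilon)\simeq\phi_t(s^\ast\mG)
\end{align}
Both ends are therefore perverse up to the same shift. By Lemma \ref{lemuniv}, the projection to $B_n$ is smooth and surjective with connected fibres. So \eqref{alphaloc} descends uniquely to an isomorphism $\alpha_n$. It is equivariant because $G$ is connected.\medskip

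Formula \eqref{alphaloc} also describes $\alpha_n$ for any generating form with $\rk F=r$, over any smooth $B'\to B_n$. Indeed, the frames of $(N,\rho)$ form an $H_r$-torsor $B''\to B'$. The induced map $B''\to B_n\times_\Lambda\Omega_r$ is smooth, since $H_r$ is transitive on the fibres of $\Omega_r\to\Lambda$. The three isomorphisms of \eqref{alphaloc} commute with smooth pullback.\medskip

To compare the choices $r$ and $r+2$, it thus suffices to use the forms $Q$ and $Q\oplus xy$. Over $\Omega_r$, the isomorphisms $\theta_Q$ and $\theta_{Q\oplus xy}$ differ by a scalar multiple of \eqref{hypplane}. The Thom-Sebastiani isomorphism is natural in each sheaf, and we apply this naturality to $\bC_{\bA^2}\to\bC_{\{x=0\}}$. It shows that $\phi_t$ takes \eqref{hypplane} to the Thom-Sebastiani isomorphism, followed by a fixed trivialization of $\phi_{xy}(\bC[2])$. So $\alpha_n$ is independent of $r$ up to a scalar.\medskip

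Finally, let $n'>n$, and work over the preimage of $B_n$ in $B_{n'}$. The Lagrangian of level $n$ is the reduction of the one of level $n'$. We must compare $\alpha_n$ with the composition:
\begin{align*}
P\xrightarrow{\ \alpha_{n'}\ }p_!\phi_t(s^\ast\mG')\to\phi_t(p_!s^\ast\mG')\simeq\phi_t(s^\ast\mG)
\end{align*}
These are morphisms of shifted perverse sheaves, so we may pass to a smooth cover with a generating form of level $n'$. It is also a generating form of level $n$, with the same function $Q$. By Lemma \ref{lemred}, both morphisms are given by \eqref{alphaloc} up to a scalar.
\end{proof}

\subsection{The period sheaf}

Let $\widetilde{\Bun}_{\Sp(\bM)}$ be the gerbe of square roots of $\mD$ over $\Bun_{\Sp(\bM)}$. Lysenko's theta sheaf \cite{Lys} is a sum of two simple perverse sheaves on this gerbe. Lafforgue and Lysenko \cite{LL} prove that, after adding a level structure at $x$, it becomes the pullback of the local theta sheaf $\mS_E$, up to a shift. Their results are stated in odd characteristic, and pass to $\bC$ by spreading out.

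\begin{theorem}\label{theotheta}
There are $G$-equivariant isomorphisms, compatible as $n$ varies:
\begin{align}\label{thetalevel}
\Theta|_{B_n}\simeq s^\ast\mS_{E_n}
\end{align}
Consequently $\Theta$ is, up to a shift, the pullback of the theta sheaf under the map $\Bun_G\to\widetilde{\Bun}_{\Sp(\bM)}$. Its stalk at $\mT$ is one-dimensional, and lies in degree $h^0(C,\mV)$.
\end{theorem}

\begin{proof}
Proposition \ref{propDT}, Lemma \ref{lemdimred} and base change give:
\begin{align*}
\Theta|_{B_n}\simeq\pi_!\phi_t(s^\ast\mG)\simeq\pi_!\Exp(s^\ast\mG)\simeq s^\ast\mS_{E_n}
\end{align*}
The middle isomorphism comes from $\phi_t\to\Exp$, which is compatible with $p_!$. After rescaling the $\alpha_n$ one after the other, these isomorphisms are therefore compatible. The stalks were computed in Section \ref{secttwotheta}.\medskip

The same proof applies over $\widetilde{\Bun}_{\Sp(\bM)}$, with its tautological square root. By the result of \cite{LL} recalled above, the period sheaf is there the shifted theta sheaf. For general $G$, the map $s$ factors through the corresponding map for $\Sp(\bM)$. This identifies $\Theta$ with the pullback of the theta sheaf over $[B_n/G]$. That stack is a bundle of affine spaces over an open substack of $\Bun_G$, so the isomorphism descends. These open substacks increase and cover $\Bun_G$, and a compatible sequence of isomorphisms over them lifts to a global one.
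\end{proof}

\section{The projective line}\label{sectP1}

In this section, $C=\bP^1$ with coordinate $z$, and $x=\infty$. We view $\Gr=G((z))/G[[z]]$ as the space of $G$-bundles on $\bP^1$ trivialized away from $0$. This lifts $u$ to a $G$-equivariant map $u:\Gr\to\mB$. By a Schubert variety we mean a closed union $X\subset\Gr$ of finitely many $G[[z]]$-orbits.

\subsection{Schubert varieties and framed bundles}

\begin{lemma}\label{lemunif}
For a Schubert variety $X$, the image $U_X=u(X)$ is open in $\mB$. It is the union of the strata of splitting type $\lambda$ with $z^\lambda\in X$. With any coefficients, the trace $u_!\omega_X\to\omega_{U_X}$ is an isomorphism.
\end{lemma}

\begin{proof}
Consider the Hecke stack of pairs of framed bundles which are identified away from $0$, with relative position in $X$. Its two projections to $\mB$ are locally trivial in the smooth topology. The trivial framed bundle is an open point of $\mB$ without automorphisms. Its preimage under the first projection is $X$, and the second projection restricts to $u$. So $u$ is an open immersion followed by a locally trivial fibration, and it is open.\medskip

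Since $\mB$ is smooth of dimension $0$, it also follows that $\omega_X$ restricts to the dualizing complex on each fibre of $u$. The stalks of $u_!\omega_X$ are therefore the homology groups of the fibres. Every point of $\mB$ is a translate under $G$ of some $u(z^\lambda)$, and the fibre over this point is:
\begin{align*}
\{h\in G[z^{-1}]\;|\;h(\infty)=1,\ hz^\lambda\in X\}
\end{align*}
It is stable under $h(z)\mapsto h(az)$, which tends to $1$ when $a\to\infty$. As $X$ is closed, the fibre is empty if $z^\lambda\notin X$, and contractible otherwise.
\end{proof}

In particular $U_X$ and $X$ have the same $G$-equivariant cohomology with coefficients in $\mu_2$. So square roots of $\mD$ on $\Bun_G$ correspond to equivariant square roots of its pullback to $\Gr$, which is the determinant bundle. From now on we assume that the anomaly vanishes, and we use the square root of \cite{BDFRT}.\medskip

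We write sections of $\mV$ as $\Phi(z)\sqrt{dz}$. Then:
\begin{align*}
E_n=\bigoplus_{-n\leq j<0}z^j\bM,\qquad E_n^\ast=\bigoplus_{0\leq j<n}z^j\bM
\end{align*}
Given $X$, choose $n$ such that $z^n\bM[[z]]\subset g\bM[[z]]\subset z^{-n}\bM[[z]]$ for all $g\in X$. The trivialization at $\infty$ lifts $u$ to a map $X\to B_n$. The resulting map $s:X\to\tL$ is given by:
\begin{align*}
L=g\bM[[z]]/z^n\bM[[z]]
\end{align*}
Increasing $n$ composes $s$ with the section $\sigma$ of Lemma \ref{lemred}.\medskip

Let $\bC^\ast$ act on functions by $z\mapsto a^2z$, and on $\sqrt{dz}$ with weight $1$. It acts on $z^j\bM$ with weight $2j+1$. So it preserves the residue pairing, and all its weights on $E_n$ are negative. On each connected component, the obstruction to lifting this action to $\mD^{1/2}$ lies in $H^2(B\bC^\ast,\mu_2)$. We replace $\bC^\ast$ by its double cover, which kills the obstruction. The map $s$ is then equivariant under $G\times\bC^\ast$. So is \eqref{thetalevel}, by the same proof.

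\subsection{Recollection on the ring object}

We put the definition of \cite{BDFRT} in finite-dimensional form. A Lagrangian lattice in $\bM((z))$ determines a module over the Weyl algebra of $\bM((z))$. The ring object $\mA$ is the $!$-pullback to $\Gr$ of a twisted D-module on the affine Grassmannian of $\Sp(\bM)$. This D-module is the complex of morphisms from the module of $\bM[[z]]$ to the family of modules of the lattices $g\bM[[z]]$.\medskip

For lattices between $z^n\bM[[z]]$ and $z^{-n}\bM[[z]]$, these morphisms are computed over the Weyl algebra of $E_n\oplus E_n^\ast$, which is the ring of differential operators on $E_n$. The module of the Lagrangian $E_n^\ast$ is the delta module at the origin, so morphisms from it are given by $i^!$. The modules of the varying Lagrangian $L$ form a D-module on $\tL\times E_n$. Over $\Omega_r$ it is the direct image of $e^Q$ along $\rho$, twisted by $\varepsilon$. This is the usual description of the vector annihilated by $L$ as a Gaussian integral.\medskip

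Applying $i^!$ gives the direct image of $e^{Q|_F}$ along $F$. This is the Fourier-Laplace transform of the direct image of $\mathcal{O}_F$ under $F\to\Sym^2F$, pulled back by $\beta\mapsto\beta|_F$. For regular monodromic modules, the Riemann-Hilbert correspondence exchanges the Fourier-Laplace and Fourier-Sato transforms \cite{Bry}. By Section \ref{secttwotheta}, we obtain the pullback of $\mS_{E_n^\ast}$. Both objects are perverse up to a shift, so this identification descends to $\tL$. The $!$-restriction of $\mA$ to $X$ is therefore:
\begin{align}\label{defA}
\mA_X=s^!\mS_{E_n^\ast}[2d],\qquad\text{and}\qquad\mathbf{A}(G,\bM)=\varinjlim_XH^\ast_G(X,\mA_X)
\end{align}
The shift places the costalk at the base point in degree $0$. Increasing $n$ tensors all the modules with a delta module, which is the isomorphism $\sigma^\ast\mG'\approx\iota_\ast\mG$. Replacing $G$ by $G\times\bC^\ast$ in \eqref{defA} gives the quantized algebra.

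\subsection{Comparison of the two definitions}

\begin{theorem}\label{theolocglob}
For a $G$-equivariant complex $\mF$ supported on a Schubert variety, there is a morphism, natural in $\mF$:
\begin{align*}
c_\mF:\mF\otimes^!\mA\to\mF\otimes u^\ast\Theta
\end{align*}
Suppose that $\mF$ is locally constant on the orbits of the rotation, which holds if it is $G[[z]]$-equivariant. Then $c_\mF$ induces an isomorphism of complexes on $BG$:
\begin{align*}
R\Gamma(\Gr,\mF\otimes^!\mA)\simeq R\Gamma(\Gr,\mF\otimes u^\ast\Theta)
\end{align*}
The same holds with $G\times\bC^\ast$ in place of $G$.
\end{theorem}

\begin{proof}
Choose $X$ containing the support of $\mF$, choose $n$ as above, and put $E=E_n$. Consider the complex $K=\mF\otimes s^\ast\mG$ on $X\times E\times\bA^1$. We have:
\begin{align*}
\mF\otimes^!\mA_X&\simeq\gamma^!(\mF\boxtimes\Exp i^!\mG)[2d]\\
&\simeq\Exp i^!\gamma^!(\mF\boxtimes\mG)[2d]\\
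&\simeq\Exp i^!K
\end{align*}
The first isomorphism is \eqref{defA}. The second holds because $i^!\mG$ is equivariant for the scaling of $t$, and the third is Lemma \ref{lemULA}. On the other hand, the projection formula and \eqref{thetalevel} give:
\begin{align*}
\Exp\pi_!K\simeq\mF\otimes s^\ast\mS_E\simeq\mF\otimes u^\ast\Theta
\end{align*}
We define $c_\mF$ by applying $\Exp$ to the morphism $i^!K\to\pi_!K$.\medskip

This is natural in $\mF$, and does not change when $X$ is enlarged. Increasing $n$ replaces $K$ by $\iota_\ast K$, modulo negligible complexes, by Lemma \ref{lemred}. This changes neither $i^!K$, nor $\pi_!K$, nor the morphism between them. Together with the compatibility in Theorem \ref{theotheta}, this shows that $c_\mF$ is independent of $n$.\medskip

The rotation acts on $\tL\times E\times\bA^1$ through $\GL(E)$, so it preserves $\mG$ and fixes $t$. Under the hypothesis on $\mF$, the complex $K$ is therefore locally constant on its orbits. The weights on $E$ are negative and $X$ is projective. By Lemma \ref{lemproj}, $R\Gamma(X,c_\mF)$ is an isomorphism. All the morphisms used are equivariant, and forgetting equivariance is conservative. This proves the equivariant statements.
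\end{proof}

\begin{theorem}\label{theoNak}
Let $\bM$ be a symplectic representation of $G$ with vanishing anomaly. For each Schubert variety $X$ there is an isomorphism of complexes on $B(G\times\bC^\ast)$:
\begin{align*}
R\Gamma(X,\mA_X)\simeq R\Gamma_c(U_X,\Theta)
\end{align*}
These isomorphisms are compatible with the inclusions of Schubert varieties. They induce an isomorphism $\mathbf{A}(G,\bM)\simeq\mH(G,\bM)$ of filtered $\bZ\times\pi_1(G)$-graded $H^\ast(BG)$-modules, and likewise for the quantized algebra.
\end{theorem}

\begin{proof}
Apply Theorem \ref{theolocglob} to $\mF=\omega_X$, then the projection formula and Lemma \ref{lemunif}. Since $\omega_{U_X}$ is the constant sheaf, we obtain:
\begin{align*}
R\Gamma(X,\mA_X)\simeq R\Gamma(X,\omega_X\otimes u^\ast\Theta)\simeq R\Gamma_c(U_X,u_!\omega_X\otimes\Theta)\simeq R\Gamma_c(U_X,\Theta)
\end{align*}
For $X\subset X'$, these isomorphisms are compatible by naturality with respect to the trace $\omega_X\to\omega_{X'}$. They respect the decompositions into connected components, which are indexed by $\pi_1(G)$ on both sides. The $U_X$ are cofinal among the quasi-compact open substacks of $\mB$. So taking equivariant cohomology and passing to the limit identifies \eqref{defA} with \eqref{defH}.
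\end{proof}

The scalar left free in the construction is fixed by sending the unit of $\mathbf{A}(G,\bM)$ to the class of the open point of $\mB$.

\section{Applications}\label{sectapp}

\subsection{The monopole formula}

For a dominant coweight $\lambda$, let $G_\lambda$ be its centralizer, and let $P_G(t;\lambda)$ be the Poincar\'e series of $BG_\lambda$. We put:
\begin{align*}
\Delta(\lambda)=-\sum_{\alpha>0}\langle\alpha,\lambda\rangle+\frac14\sum_\chi|\langle\chi,\lambda\rangle|
\end{align*}
Here $\alpha$ runs over the positive roots, and $\chi$ over the weights of $\bM$ with multiplicity.

\begin{corollary}\label{cormonopole}
The $H^\ast(BG)$-module $\mH(G,\bM)$ is free. The step of its filtration indexed by $X$ has Poincar\'e series:
\begin{align*}
\sum_{\lambda\text{ dominant},\ z^\lambda\in X}t^{2\Delta(\lambda)}P_G(t;\lambda)
\end{align*}
Moreover, the compactly supported cohomology of the stack $\mM$ is given by:
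\begin{align*}
H^\ast_c(\mM,P)\simeq\mathbf{A}(G,\bM)\otimes_{H^\ast(BG)}H_c^\ast(BG)
\end{align*}
\end{corollary}

\begin{proof}
Evaluate at $\infty$ the automorphisms of the bundle of type $\lambda$. The image is a parabolic subgroup with Levi factor $G_\lambda$, and the kernel is unipotent of dimension $\sum_{\alpha>0}\langle\alpha,\lambda\rangle$. In particular the automorphism group is connected. By Theorem \ref{theotheta}, $\Theta$ is constant of rank one on this stratum, in degree $k(\lambda)=\frac12\sum_\chi|\langle\chi,\lambda\rangle|$. The stratum therefore contributes to $R\Gamma_c(U_X,\Theta)$ the cohomology of a partial flag variety, starting in degree $2\Delta(\lambda)$.\medskip

The nonzero weights of $\bM$ come in opposite pairs, so $k(\lambda)$ is additive modulo $2$. For a coroot $\alpha^\vee$, it is congruent to $\frac12\sum_\chi\langle\chi,\alpha^\vee\rangle^2$. Up to sign, this is the degree of $\mD$ on the affine root curve joining $1$ to $z^{\alpha^\vee}$ in $\Gr$. It is even because $\mD$ has a square root.\medskip

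On each connected component, all contributions thus have the same parity. Since $BG$ is simply connected and has no odd cohomology, $R\Gamma_c(U_X,\Theta)$ is a sum of shifted constant sheaves on $BG$. For the same reason, the maps given by enlarging $X$ are split injective. This proves the first two assertions. The last one follows by applying $R\Gamma_c(BG,-)$ and Theorem \ref{theoNak}.
\end{proof}

\subsection{Hecke translates of the period sheaf}

For a representation $V$ of the Langlands dual group, let $\IC_V$ be its Satake sheaf, and $T_V$ the corresponding Hecke functor at $0$. We normalize $T_V$ so that the stalk of $T_VK$ at the trivial bundle is $R\Gamma(\Gr,\IC_V\otimes u^\ast K)$. The groups $H^\ast_G(\Gr,\IC_V\otimes^!\mA)$ are the multiplicity spaces of the Plancherel algebra of $\bM$ in the sense of \cite{BZSV}.

\begin{corollary}\label{corHecke}
Let $j:BG\to\Bun_G(\bP^1)$ be the inclusion of the trivial bundle. There is an isomorphism of graded $H^\ast(BG)$-modules, natural in $V$:
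\begin{align*}
H^\ast(BG,j^\ast T_V\Theta)\simeq H^\ast_G(\Gr,\IC_V\otimes^!\mA)
\end{align*}
\end{corollary}

\begin{proof}
This is Theorem \ref{theolocglob} for $\mF=\IC_V$.
\end{proof}

\begin{thebibliography}{BDFRT}

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BBBJ]{BBBJ} O. Ben-Bassat, C. Brav, V. Bussi, D. Joyce, \emph{A `Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications}, Geom. Topol. 19 (2015).

\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[BT]{BT} T. M. Botta, S. Tamagni, \emph{Quasimap critical cohomology, Coulomb branches, and quantum groups}, arXiv:2608.29400.

\bibitem[Bra]{Bra} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[BBDJS]{BBDJS} C. Brav, V. Bussi, D. Dupont, D. Joyce, B. Szendr\H{o}i, \emph{Symmetries and stabilization for sheaves of vanishing cycles}, J. Singul. 11 (2015).

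\bibitem[BDFRT]{BDFRT} A. Braverman, G. Dhillon, M. Finkelberg, S. Raskin, R. Travkin, \emph{Coulomb branches of noncotangent type}, arXiv:2201.09475.

\bibitem[BFN]{BFN} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).

\bibitem[Bry]{Bry} J.-L. Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque 140--141 (1986).

\bibitem[CHZ]{CHZ} S. Cremonesi, A. Hanany, A. Zaffaroni, \emph{Monopole operators and Hilbert series of Coulomb branches of $3d$ $\mathcal N=4$ gauge theories}, J. High Energy Phys. (2014).

\bibitem[Dav]{Dav} B. Davison, \emph{The critical CoHA of a quiver with potential}, Q. J. Math. 68 (2017).

\bibitem[DP]{DP} B. Davison, T. P\u{a}durariu, \emph{Deformed dimensional reduction}, Geom. Topol. 26 (2022).

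\bibitem[Des]{Des} P. Descombes, \emph{Hyperbolic localization in Donaldson-Thomas theory}, preprint (2025).

\bibitem[GR]{GR} V. Ginzburg, N. Rozenblyum, \emph{Gaiotto's Lagrangian subvarieties via derived symplectic geometry}, Algebr. Represent. Theory 21 (2018).

\bibitem[H\"or]{Hor} L. H\"ormander, \emph{Fourier integral operators I}, Acta Math. 127 (1971).

\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer (1990).

\bibitem[KKPS]{KKPS} A. Khan, T. Kinjo, H. Park, P. Safronov, \emph{Period sheaves via perverse pullbacks}, preprint (2025).

\bibitem[LL]{LL} V. Lafforgue, S. Lysenko, \emph{Geometric Weil representation: local field case}, Compos. Math. 145 (2009).

\bibitem[Lys]{Lys} S. Lysenko, \emph{Moduli of metaplectic bundles on curves and theta-sheaves}, Ann. Sci. \'Ec. Norm. Sup. 39 (2006).

\bibitem[Mum]{Mum} D. Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ec. Norm. Sup. 4 (1971).

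\bibitem[Nak]{Nak} H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, I}, Adv. Theor. Math. Phys. 20 (2016).

\bibitem[Tam]{Tam} D. Tamarkin, \emph{Microlocal condition for non-displaceability}, arXiv:0809.1584.

\bibitem[Tel]{Tel} C. Teleman, \emph{Coulomb branches for quaternionic representations}, preprint (2022).

\end{thebibliography}

\end{document}
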